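\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemm}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{assu}[teor]{Assumption}
\newtheorem{osse}[teor]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\teta}{\vartheta}
\newcommand{\de}{\partial}
\newcommand{\td}{\tilde d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}
\begin{document}

\title{Mullins--Sekerka and Stefan problems as limits\\
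of Ising models with nonlocal interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We derive two free boundary problems with surface tension from
stochastic Ising models with a Kac interaction, in any dimension $n\ge2$ and
at any subcritical temperature. Under Kawasaki dynamics, the phase boundary
converges to the anisotropic Mullins--Sekerka flow. Under Glauber dynamics
coupled with heat conduction, it converges to a solution of the Stefan problem
with anisotropic Gibbs--Thomson law and kinetic undercooling. The limit is
taken in one step, and the ratio of the system size to the interaction range
may grow like a small power of the range. The results hold for prepared initial
data, as long as the limit is smooth, and locate the random interface within a
bounded number of interaction ranges. The same estimates justify the interface
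conditions obtained formally for the nonlocal phase-field system with a general
potential.
\end{abstract}

\noindent {\bf AMS (MOS) subject classification:}~~35B25, 35R37, 60K35, 80A22, 82C24.

\section{Introduction}

The motion of a phase boundary can be described on three scales. On the largest
one the boundary is a hypersurface, and the temperature $\teta$ solves a Stefan
problem in which the melting point is corrected by curvature (the
Gibbs--Thomson law). If specific heat and kinetic undercooling are neglected,
this is the Mullins--Sekerka problem. On an intermediate scale the boundary is a
layer of width $\eps$, across which an order parameter $\chi$ changes sign. If
the interactions are not expanded in gradients, Caginalp's phase-field model
\cite{C} takes the form
\begin{align}\label{pf1}
 &\teta_t+\chi_t-\Delta\teta=0,\\
 \label{pf2}
 &\eps^2\chi_t-K_\eps*\chi+\chi+W'(\chi)=\eps\teta,
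\end{align}
where $K_\eps(x)=\eps^{-n}K(x/\eps)$ and $W$ is a double-well potential. For
fixed $\eps$, well-posedness, separation from the pure states and attractors
were studied by Grasselli and Schimperna \cite{GS} (see also the references
therein). The conserved counterpart of \eqref{pf1}--\eqref{pf2} is the equation
of Giacomin and Lebowitz,
\begin{equation}\label{GL}
 \chi_t=\cN(\chi):=\eps^{-1}\dive\big(\nabla\chi-\beta(1-\chi^2)\nabla K_\eps*\chi\big),
\end{equation}
where $\beta$ is an inverse temperature. On the smallest scale there are spins,
and $K$ is the potential through which they interact. A main reason for studying
nonlocal models is that they should connect the spins with the free boundary
problem.

Without a conservation law this connection has been established. Motion by mean
curvature was derived from Glauber dynamics with Kac potentials by De~Masi,
Orlandi, Presutti and Triolo \cite{DOPT} and by Katsoulakis and Souganidis
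\cite{KS1}, who also treated anisotropic interactions \cite{KS2}; see \cite{FT}
for Glauber--Kawasaki dynamics. These works use the comparison principle, which
fails when mass or energy is conserved. In that case the mesoscopic equations
were derived from spins for \emph{fixed} $\eps$, by Giacomin and Lebowitz
\cite{GL1} for \eqref{GL} and by Dirr and Luckhaus \cite{DL} for a variant of
\eqref{pf1}--\eqref{pf2}. The limit $\eps\searrow0$ was computed by formal
asymptotics in \cite{GL2} and by Chen, Caginalp and Esenturk \cite{CCE}. As a
step towards a proof, Orlandi \cite{O} obtained an $H^{-1}$ lower bound for the
linearized operator in the isotropic case. For the local Cahn--Hilliard and
Caginalp equations, convergence is due to Alikakos, Bates and Chen \cite{ABC}
and to Caginalp and Chen \cite{CC}. To our knowledge, neither the
Mullins--Sekerka problem nor the Stefan problem with Gibbs--Thomson law has been
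derived from a particle system (cf.~\cite{S} for the expected picture).

Here we give such a derivation for both problems. The difficulty is that the
spins solve the mesoscopic equations only up to a rough random error, and a
direct Gronwall argument amplifies this error by $\exp(C\eps^{-3})$ for
\eqref{GL}. We show that near a smooth moving front the amplification is only a
power of $1/\eps$, even for errors measured in weak norms. We then show that the
errors of the spin systems are bounded by a negative power of the system size.

Several ideas come from earlier work. Combining approximate solutions of high
order with a spectral bound goes back to \cite{MS,Ch1,ABC,CC}, and correcting
the limit motion order by order is in the spirit of \cite{CCO}. Strict convexity
of the surface tension is known \cite{KS2,BBP}. The weighted $H^{-1}$ norm is a
usual tool for variable mobilities (see \cite{CGGG}), and
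Lemma~\ref{l:repl} is a quantitative form of the entropy method of \cite{GPV}.

The paper is organized as follows. Section~\ref{sec:main} states the results on
the spin systems. Approximate solutions are constructed in
Section~\ref{sec:approx}, and their stability is proved in
Section~\ref{sec:stab}. Sections~\ref{sec:K} and~\ref{sec:G} contain the proofs
of the two main theorems. Section~\ref{sec:pf} deals with
\eqref{pf1}--\eqref{pf2}.

\section{Sharp interface results}\label{sec:main}

We work on $\TT=\RR^n/\mathbb Z^n$, $n\ge2$, and set $Q=\TT\times(0,T)$. We write
$\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\TT)$,
and $\|\cdot\|_{-1}$ for the norm of $H^{-1}(\TT)$. The letters $C$ and $\kappa$
denote positive constants independent of $\eps$, of time and of the size of the
lattice. The parameter $\eps$ is always small.

\begin{assu}\label{a:K}
The kernel $K\in C_c^\infty(\RR^n)$ is even and nonnegative, with $K(0)>0$ and
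$\int K=1$. No rotational symmetry is required.
\end{assu}

\begin{assu}\label{a:W}
The potential $W$ is smooth on an open interval $I\supset[-u_*,u_*]$, where
$u_*>0$, and $W(\pm u_*)=W'(\pm u_*)=0<W''(\pm u_*)$. Moreover, $W'$ has exactly
one zero in $(-u_*,u_*)$, and $g(r):=r+W'(r)$ satisfies $g'>0$ on $[-u_*,u_*]$.
\end{assu}

\noindent For the spin systems, $W$ is the logarithmic potential defined by
\begin{equation}\label{ising}
 g(r)=\beta^{-1}\artanh r,\qquad \beta>1,\qquad u_*=\tanh(\beta u_*)>0,
\end{equation}
which satisfies Assumption~\ref{a:W}.

For $p\in\RR^n\setminus\{0\}$ put $K_pv(z)=\int K(y)v(z-p\cdot y)\,dy$, $z\in\RR$.
This is the convolution with a smooth, even, compactly supported probability
density. By the existence and uniqueness theorems for bistable fronts in
\cite{BFRW,Ch2}, there is exactly one nondecreasing function $q=q(\cdot,p)$ with
\begin{equation}\label{front}
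 g(q)=K_pq,\qquad q(\pm\infty)=\pm u_*,\qquad q(0)=0.
\end{equation}
We write $q'=\de_zq$. The surface tension and the kinetic coefficient are
\[
 \sigma(p)=\int_\RR\Big(W(q)+\frac14\int K(y)\big(q(z)-q(z-p\cdot y)\big)^2dy\Big)dz,
 \qquad \mu(p)=\int_\RR\tau_0(q)\,q'^2\,dz,
\]
where the function $\tau_0\ge0$ depends on the dynamics.

Let $\Gamma=(\Gamma_t)_{t\in[0,T]}$ be a smooth family of closed hypersurfaces
separating $\TT$ into the phases $\Omega_t^\pm$. Let $d$ be the signed distance
from $\Gamma_t$, positive in $\Omega_t^+$, smoothly modified outside a tubular
neighbourhood $\{|d|\le3\delta\}$. On $\Gamma$ we set $\nu=\nabla d$ and
$V=\de_td$, and $H_\sigma=-D^2\sigma(\nu):D^2d$ is the anisotropic mean
curvature. With $[v]=v^+-v^-$, the limit problem is
\begin{equation}\label{limit}
\begin{aligned}
 &c\,\teta_t=m_*\Delta\teta&&\text{in }\Omega_t^\pm,\\
 &[\teta]=0,\qquad 2u_*V=m_*[\de_\nu\teta],\qquad
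 2u_*\teta=H_\sigma+\mu(\nu)V&&\text{on }\Gamma_t.
\end{aligned}
\end{equation}
A solution $(\Gamma,\teta)$ is \emph{smooth} if $\teta$ is $C^\infty$ on the
closure of each space-time phase. From any smooth solution we construct in
Proposition~\ref{p:approx} smooth functions $(\chi_0^\eps,\teta_0^\eps)$ on $\TT$,
called \emph{prepared data}. Up to $O(\eps)$, $\teta_0^\eps$ equals
$\teta(\cdot,0)$, while $\chi_0^\eps$ equals a translate of the front
$q(d/\eps,\nabla d)$ near $\Gamma_0$ and $\pm u_*$ elsewhere.

We now describe the spin systems. Divide $\TT$ into $L^n$ cubic cells of side
$1/L$, and let $P$ be the operator of averaging over cells. A
\emph{configuration} is a function $s$ equal to $1$ or $-1$ on each cell. Its
energy is
\[
 \mathcal H(s)=-\frac{L^n}2\int_\TT s\,K_\eps*s,
\]
so the interaction range is of order $\eps L$ lattice spacings. We assume that
\begin{equation}\label{scale}
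 L\ge\eps^{-(n+4)(8n+19)},
\end{equation}
and that initially the spins are independent, with $\EE s(0)=P\chi_0^\eps$.

In the \emph{Kawasaki dynamics}, the spins of two adjacent cells are exchanged at
rate $\eps^{-1}L^2\exp(-\frac\beta2(\mathcal H(s')-\mathcal H(s)))$, where $s'$
is the configuration after the exchange.

\begin{teor}\label{t:K}
Let Assumption~\ref{a:K} and \eqref{ising} hold. Let $(\Gamma,\teta)$ be a smooth
solution on $[0,T]$ of the Mullins--Sekerka problem, that is, of \eqref{limit}
with $c=0$, $\tau_0=0$ and $m_*=\beta(1-u_*^2)$. There exist $C,\eps_0>0$ with
the following property. If $\eps\le\eps_0$ and \eqref{scale} holds, then with
probability at least $1-C\eps$ the Kawasaki dynamics satisfies, for all
$t\in[0,T]$,
\begin{align}\label{r1}
 &\|s(t)-u_*\sign d\|_{-1}\le C\eps,\\
 \label{r2}
 &\sign(K_\eps*s(t))=\sign d&&\text{where }|d|\ge C\eps,\\
 \label{r3}
 &\Big|K_\eps*s(t)-u_*\sign d-\frac{\eps\teta}{W''(u_*)}\Big|\le C\eps^2
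 &&\text{where }|d|\ge\sqrt\eps.
\end{align}
\end{teor}

In the \emph{Glauber dynamics with heat conduction}, a variant of the model of
\cite{DL}, the state is a pair $(s,\teta^\eps)$ with
$\teta^\eps(0)=\teta_0^\eps$. The spin of each cell flips at rate
\[
 \frac1{2\eps^2}\big(1-s\tanh(\beta Ph)\big),\qquad h=K_\eps*s+\eps\teta^\eps.
\]
A flip leaves $\teta^\eps+s$ unchanged, and between flips $\teta^\eps$ solves the
heat equation $\teta^\eps_t=\Delta\teta^\eps$ on $\TT$.

\begin{teor}\label{t:G}
Let Assumption~\ref{a:K} and \eqref{ising} hold. Let $(\Gamma,\teta)$ be a smooth
solution on $[0,T]$ of the Stefan problem \eqref{limit} with $c=m_*=1$ and
$\tau_0(r)=1/(\beta(1-r^2))$. There exist $C,\eps_0>0$ with the following
property. If $\eps\le\eps_0$ and \eqref{scale} holds, then with probability at
least $1-C\eps$ the Glauber dynamics with heat conduction satisfies
\eqref{r1}--\eqref{r3} for all $t\in[0,T]$, and
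$\|\teta^\eps-\teta\|_{L^2(Q)}\le C\eps$.
\end{teor}

\begin{osse}
In terms of the range $R=\eps L$, condition \eqref{scale} allows
$R\ll L\le R^{1+\alpha}$ with $\alpha=1/((n+4)(8n+19))$. We do not claim that this
exponent is optimal, and interactions of fixed range are not covered. As in
\cite{ABC,CC}, the data are prepared and the smooth limit solution is taken as
given. For local existence in the isotropic case see \cite{ES,CR}.
\end{osse}

\section{Approximate solutions}\label{sec:approx}

All the mesoscopic equations we need have the form
\begin{align}\label{m1}
 &c\,\teta_t+\chi_t=\dive(m(\chi)\nabla\teta),\\
 \label{m2}
 &\eps^2\tau(\chi,h)\chi_t+g(\chi)=h,\qquad h:=K_\eps*\chi+\eps\teta.
\end{align}
We consider two cases.
\begin{itemize}
\item[(C)] $c=0$, $\tau=0$, $m(r)=\beta(1-r^2)$, and \eqref{ising} holds. This is
\eqref{GL}.
\item[(N)] $c=1$, $m=1$, and \eqref{m2} is $\eps^2\chi_t=\Phi(\chi,h)$. Here either
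$\Phi(r,h)=\tanh(\beta h)-r$ and \eqref{ising} holds, or $\Phi(r,h)=h-g(r)$. The
function $\tau=(h-g(r))/\Phi$ is smooth and positive.
\end{itemize}
When $\Phi=h-g(r)$, we modify $g$ outside a neighbourhood of $[-u_*,u_*]$ so that
$g'\ge\kappa$ and $g',g''$ are bounded on $\RR$. Thus in case (N) we have
$\de_r\Phi\le-\kappa$ and $\de_h\Phi>0$, and the first and second derivatives of
$\Phi$ are bounded. In all cases $m_*=m(\pm u_*)$ and $\tau_0(r)=\tau(r,g(r))$.

\subsection{Planar fronts}

Set $\ell_p:=g'(q)-K_p$.

\begin{lemm}\label{l:front}
{\rm(i)} The function $q$ is smooth in $(z,p)$ and $q'>0$. Moreover, $q'$ and its
derivatives decrease rapidly in $z$, locally uniformly in $p$.

{\rm(ii)} If $f$ is a Schwartz function with $\int fq'=0$, then $\ell_pv=f$ has a
unique Schwartz solution orthogonal to $q'$. It depends smoothly on $(p,f)$.

{\rm(iii)} We have
\begin{equation}\label{hess}
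 \de_{ij}\sigma(p)=\iint K(y)\,y_i\,q'(z)\Big(\frac{y_j}2q'(z-p\cdot y)
 -\de_{p_j}q(z-p\cdot y)\Big)dy\,dz,
\end{equation}
and $\xi\cdot D^2\sigma(p)\xi>0$ whenever $\xi$ is not parallel to $p$.
\end{lemm}

\begin{proof}
Since $q=g^{-1}(K_pq)$, the front is smooth in $z$ with bounded derivatives. As
$g'(q)q'=K_pq'$ and $K(0)>0$, the zero set of $q'$ is open, hence empty.

Let $B_j$ be the space of continuous $v$ with $(1+|z|)^jv$ bounded. Since
$g'(\pm u_*)>1$, we can write $1/g'(q)=a_1+a_2$ with $\sup|a_1|<1$ and $a_2$
compactly supported. For the equivalent weight $(A+|z|)^j$ with $A$ large,
$a_1K_p$ is a contraction of $B_j$, while $a_2K_p$ is compact from $B_0$ to $B_j$.
So $\ell_p$ is Fredholm of index zero on $B_j$, and $q'\in B_j$ for all $j$. For
$v=fq'\in B_2$, the relation $\ell_pq'=0$ gives
\begin{equation}\label{gs1}
 \int v\,\ell_pv=\frac12\iint K(y)q'(z)q'(z-p\cdot y)\big(f(z)-f(z-p\cdot y)\big)^2dy\,dz.
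\end{equation}
Hence the kernel of $\ell_p$ is spanned by $q'$, and by symmetry the range is the
orthogonal complement of $q'$. Derivatives of a solution of $\ell_pv=f$ are
estimated by differentiating $v=(f+K_pv)/g'(q)$.

For $p$ near $p_0$, the implicit function theorem now gives a smooth branch
$(\tilde q,\lambda)$ with
\[
 g(\tilde q)-K_p\tilde q=\lambda q'(\cdot,p_0),\qquad \tilde q(0)=0,\qquad
 \tilde q-q(\cdot,p_0)\in B_j .
\]
Testing by $\tilde q'$ and using $W(u_*)=W(-u_*)$, we get $\lambda=0$. By continuity,
$\tilde q'>0$ on a large interval. Outside it $g'(\tilde q)>1$, so $\tilde q'$ has no
negative minimum. Thus $\tilde q=q(\cdot,p)$, and (i) and (ii) follow.

As $q$ is a critical point of the energy defining $\sigma$, we have
$\de_i\sigma=\frac12\iint K(y)y_i\,q(z+p\cdot y)q'(z)$. Differentiating again,
integrating by parts in $z$ and changing $y$ into $-y$, we obtain \eqref{hess}.
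Finally, $v=\xi\cdot\nabla_pq$ solves
$\ell_pv=-\int K(y)(\xi\cdot y)q'(z-p\cdot y)\,dy$. With $f=v/q'$, formulas
\eqref{hess} and \eqref{gs1} give
\[
 \xi\cdot D^2\sigma\,\xi=\frac12\iint K(y)q'(z)q'(z-p\cdot y)
 \big(\xi\cdot y+f(z)-f(z-p\cdot y)\big)^2dy\,dz.
\]
This vanishes only if $\xi\cdot y$ is a function of $p\cdot y$ near $y=0$.
\end{proof}

\subsection{Two-scale expansion}

Let $\zeta$ be a smooth function of $d$, equal to $1$ for $|d|\le\delta$ and to $0$
for $|d|\ge2\delta$, with $0\le\zeta\le1$. Let $\pi$ be the projection onto $\Gamma_t$,
and extend functions on $\Gamma$ by $Ea=\zeta\,a\circ\pi$. Fix a smooth
nondecreasing $\eta(z)$, equal to $0$ for $z\le-1$ and to $1$ for $z\ge1$.

Let $\cA$ be the class of functions $F(z,x,t,\eps)$, smooth up to $\eps=0$, such
that $\de_zF$ and all its derivatives decrease rapidly in $z$, uniformly in the other
variables. We write $F^\pm$ for the limits as $z\to\pm\infty$, and $\cS$ for the
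subclass where $F^\pm=0$.

We first expand around an \emph{arbitrary} macroscopic state near
$(\Gamma,\teta)$. Such a state is a triple $Y=(\rho,\teta^-,\varkappa)$, where
$\rho\in C^\infty(\Gamma)$ is small in $C^1$ and
$\teta^-,\varkappa\in C^\infty(\overline Q)$. We put
\[
 \td=d-E\rho,\qquad \tilde\Gamma=\{\td=0\},\qquad \teta^+=\teta^-+\td\varkappa,
\]
and identify $\tilde\Gamma$ with $\Gamma$ through $\pi$. After smooth extension from
each phase, the given solution corresponds to a state
$Y_0=(0,\teta_0^-,\varkappa_0)$.

If $\chi$ and $\teta$ are the values of $U,\Theta\in\cA$ at $z=\td/\eps$, then
$\eps\nabla$, $\eps\de_t$ and $K_\eps*$ act as
$D=\nabla\td\,\de_z+\eps\nabla_x$, $D_t=\de_t\td\,\de_z+\eps\de_t$ and
\[
 \cK F=\int K(y)F\Big(z-y\cdot\int_0^1\nabla\td(x-\eps\lambda y,t)\,d\lambda,\;
 x-\eps y,t,\eps\Big)dy.
\]
These operators preserve $\cA$. The residuals of \eqref{m1}, multiplied by $\eps^2$, and
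of \eqref{m2} are therefore the values of
\begin{align*}
 R_1&=\eps D_t(c\Theta+U)-D\cdot(m(U)D\Theta),\\
 R_2&=\eps\tau(U,\cK U+\eps\Theta)D_tU+g(U)-\cK U-\eps\Theta,
\end{align*}
which belong to $\cA$. The functions $f^\pm:=\eps^{-2}R_1^\pm$ are smooth up to $\eps=0$.

We write $F\equiv G$ if $F-G\in(\td-\eps z)\cS$, so that $F=G$ at $z=\td/\eps$. Note that
\begin{equation}\label{divis}
 B\in\cS,\quad B=0\text{ on }\RR\times\tilde\Gamma\qquad\Longrightarrow\qquad
 B\equiv\eps z\,B/\td\in\eps\cS.
\end{equation}

\begin{lemm}\label{l:two}
Fix $N\ge2$. To each $Y$ one can associate $U,\Theta\in\cA$ and smooth functions
$f^1,f^2$ on $\Gamma$, all polynomial in $\eps$, such that
\begin{equation}\label{res}
\begin{aligned}
 R_1&\equiv\eps^2\big(\eta f^++(1-\eta)f^-\big)+\eps\eta'Ef^1+\eps^NS_1,\qquad &S_1&\in\cS,\\
 R_2&\equiv\eps\eta'Ef^2+\eps^NS_2,&S_2&\in\cA.
\end{aligned}
\end{equation}
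If $Y$ depends smoothly on finitely many parameters, so do all these functions. At
$\eps=0$ we have $f^\pm=c\,\teta_t^\pm-m_*\Delta\teta^\pm$ and, on $\tilde\Gamma$,
\begin{equation}\label{f12}
\begin{aligned}
 f^1&=2u_*\de_t\td-m_*\nabla\td\cdot\nabla(\teta^+-\teta^-),\\
 f^2\textstyle\int\eta'q'\,dz&=\mu(\nabla\td)\de_t\td-D^2\sigma(\nabla\td):D^2\td-2u_*\teta^-.
\end{aligned}
\end{equation}
\end{lemm}

\begin{proof}
Here $q=q(z,\nabla\td)$. We start from
\[
 U_0=\zeta q+(1-\zeta)u_*(2\eta-1),\qquad \Theta_0=\teta^-+\eta\,\td\varkappa.
\]
At $\eps=0$, $R_2$ belongs to $\cS$ and vanishes near $\tilde\Gamma$, while
$R_1=-|\nabla\td|^2(m(U_0)\eta')'\td\varkappa$. By \eqref{divis}, \eqref{res} holds with
exponent $1$ in place of $N$ and with $f^1=f^2=0$.

Suppose that \eqref{res} holds with exponent $j\ge1$, and evaluate $S_1,S_2$ at
$\eps=0$. We add $\eps^jU_j$ to $U$ and $\eps^j\Theta_j$ to $\Theta$. At order $\eps^j$,
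this changes $R_2$ and $R_1$ respectively by
\[
 g'(U_0)U_j-K_{\nabla\td}U_j\qquad\text{and}\qquad
 -|\nabla\td|^2\big(m(U_0)\Theta_j'+m'(U_0)U_j\Theta_0'\big)'.
\]
Note that $\Theta_0'=0$ on $\tilde\Gamma$. Let
\[
 \hat U=-\eta\frac{S_2^+}{W''(u_*)}-(1-\eta)\frac{S_2^-}{W''(-u_*)},\qquad
 \hat S=S_2+g'(U_0)\hat U-K_{\nabla\td}\hat U\in\cS.
\]
On $\tilde\Gamma$ define $f^2_j$ by
$f^2_j\int\eta'q'=\int\hat Sq'=\int S_2q'$. Solve
$\ell_{\nabla\td}\,v=f^2_j\eta'-\hat S$ by Lemma~\ref{l:front}(ii), and set
$U_j=\hat U+Ev$. Next, on $\tilde\Gamma$ let $f^1_j=\int S_1\,dz$, and set $\Theta_j=Ew$,
where
\[
 w(-\infty)=0,\qquad |\nabla\td|^2m(q)\,w'(z)=\int_{-\infty}^z(S_1-f_j^1\eta').
\]
Add $\eps^{j-1}f^i_j$ to $f^i$. The new remainders of order $\eps^j$ belong to $\cS$
and vanish on $\tilde\Gamma$. By \eqref{divis}, \eqref{res} holds with exponent $j+1$.
No step involves a choice, and each step preserves smooth dependence on parameters.

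For $j=1$, writing $p=\nabla\td$ and $H=D^2\td$, we find on $\tilde\Gamma$
\begin{align*}
 S_1&=\de_t\td\,q'-\big(m(q)\,p\cdot\nabla_x\Theta_0\big)'-|p|^2\varkappa\,\big(z\,m(q)\eta'\big)',\\
 S_2&=\tau_0(q)\de_t\td\,q'-\teta^--\int K(y)\Big(\frac{y\cdot Hy}2\,q'-Hy\cdot\nabla_pq\Big)(z-p\cdot y)\,dy.
\end{align*}
Integrating $S_1$ and $S_2q'$ in $z$ and using \eqref{hess}, we get \eqref{f12}.
\end{proof}

\subsection{Correction of the interface}

The map $x\mapsto x+(E\rho)\nabla d$ sends $\Omega_t^\pm$ onto $\{\pm\td>0\}$. Using it,
we regard $f^\pm$ as functions on the closures of the fixed phases, and we set
$\mathbf F(Y,\eps)=(f^+,f^-,f^1,f^2)$. By \eqref{limit} and \eqref{f12},
$\mathbf F(Y_0,0)=0$.

\begin{lemm}\label{l:onto}
The derivative of $\mathbf F(\cdot,0)$ at $Y_0$ is surjective on smooth functions.
\end{lemm}

\begin{proof}
Denote by $\rho$ and $w^\pm$ the variations of the height and of $\teta^\pm$. They
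are arbitrary, except that $[w]=-\varkappa_0\rho$ on $\Gamma$. Hence we must solve,
for given smooth $G^\pm,G_1,G_2$,
\begin{align}\label{l1}
 &c\,w^\pm_t-m_*\Delta w^\pm=G^\pm,\qquad [w]=-\varkappa_0\rho,\\
 \label{l2}
 &2u_*\rho_t+m_*[\de_\nu w]=P_1\rho+G_1,\\
 \label{l3}
 &\mu(\nu)\rho_t-D^2\sigma(\nu):\nabla_\Gamma^2\rho+2u_*w^-=P_2\rho+G_2.
\end{align}
Here $P_1,P_2$ are first order differential operators on $\Gamma_t$, which we
parametrize over $\Gamma_0$. No initial condition is prescribed.

In case (C), \eqref{l3} and the jump condition express the traces of $w^\pm$ in terms
of $\rho$. We solve the Dirichlet problems in \eqref{l1} and insert the result in
\eqref{l2}. The Dirichlet-to-Neumann maps are pseudodifferential operators with
principal symbol $|\xi|$ \cite[Ch.~7]{T}. We thus obtain $\rho_t+A(t)\rho=G$, where $G$
is smooth and $A(t)$ has principal symbol
$m_*|\xi|\,\xi\cdot D^2\sigma(\nu)\xi/(2u_*^2)$. This symbol is positive by
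Lemma~\ref{l:front}(iii). G\aa rding's inequality gives energy estimates in every
Sobolev space, hence a smooth solution with $\rho(0)=0$.

In case (N), we extend the geometry, the coefficients and the data smoothly to an
interval $[-t_0,T]$, in such a way that the data vanish near $-t_0$. Let $C^l$ denote
the parabolic H\"older spaces with vanishing initial traces, and let $l>1$ be
noninteger. We use the Schauder theory for parabolic equations and transmission problems
\cite[Chs.~IV and~VII]{LSU}. Given $\rho\in C^{l+2}$, problem \eqref{l1}--\eqref{l2}
has a unique solution $w^\pm\in C^{l+1}$. With this $w^-$, the uniformly parabolic
equation \eqref{l3} has a unique solution $\hat\rho\in C^{l+3}$. The linear part of
the affine map $\rho\mapsto\hat\rho$ is compact on $C^{l+2}$. It has no nonzero fixed
point, since it is causal and has norm $O(t^{1/2})$ on time intervals of length $t$.
By the Fredholm alternative the affine map has a fixed point, which is smooth by
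bootstrapping.
\end{proof}

From now on we set
\[
 k:=4n+6,\qquad \omega:=1+\eps^{-1}(1+|d|/\eps)^{-2}.
\]

\begin{prop}\label{p:approx}
There exist $U,\Theta\in\cA$ and $\rho_1\in C^\infty(\Gamma)$ such that the values
$\chi_A,\teta_A$ of $U,\Theta$ at $z=d/\eps$ solve \eqref{m1}--\eqref{m2} up to
errors $O(\eps^{k+2})$ in $C^2(\TT)$, uniformly in $t$. At $\eps=0$ we have
$U=q(z-E\rho_1,\nabla d)$ for $|d|\le\delta$. Moreover,
\begin{gather}\label{b1}
 |\chi_A-u_*\sign d|\le C\eps\omega,\qquad |\chi_A|\le u_*+C\eps,\qquad
 |\teta_A-\teta|\le C\eps,\\
 \label{b2}
 |\de_t\chi_A|+|\nabla\chi_A|\le C\omega,\qquad |\nabla\teta_A|\le C,\\
 \label{b3}
 \chi_A=\pm u_*+\eps\teta/W''(\pm u_*)+O(\eps^2)\qquad\text{where }\pm d\ge\sqrt\eps/2.
\end{gather}
\end{prop}

\noindent The prepared data are $(\chi_0^\eps,\teta_0^\eps):=(\chi_A,\teta_A)|_{t=0}$.

\begin{proof}
Take $N=k+6$ in Lemma~\ref{l:two}. Suppose that
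$Y^\eps=Y_0+\dots+\eps^{j-1}Y_{j-1}$ satisfies
$\mathbf F(Y^\eps,\eps)=\eps^jG+O(\eps^{j+1})$ in $C^\infty$. This is true for $j=1$.
By Lemma~\ref{l:onto}, choose $Y_j$ with $D_Y\mathbf F(Y_0,0)Y_j=-G$. Since
$\mathbf F(Y_0+\sum\lambda_iY_i,\eps)$ is smooth in $(\lambda,\eps)$, we get
$\mathbf F(Y^\eps+\eps^jY_j,\eps)=O(\eps^{j+1})$. After finitely many steps,
$\mathbf F(Y^\eps,\eps)=O(\eps^N)$.

Then $f^\pm$ and their derivatives are $O(\eps^N)$ in $\{\pm\td\ge0\}$. By Taylor's
formula the same holds in $\{\pm\td\ge-\eps\}$. Thus, by \eqref{res}, $R_1$ and $R_2$ are
$O(\eps^N)$ at $z=\td/\eps$, and each derivative costs a factor $\eps^{-1}$.

The height in $Y^\eps$ is a polynomial $\rho^\eps=\eps\rho_1+\dots$, and
$\td/\eps=d/\eps-E(\rho^\eps/\eps)$. A smooth shift of $z$ therefore replaces $\td$
by $d$. The bounds \eqref{b1}--\eqref{b2} follow from the form of $U_0$ and $\Theta_0$.
In particular, $\eps^{-1}\de_z\Theta_0=\eps^{-1}\eta'\td\varkappa$ is bounded at
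$z=\td/\eps$. Finally, \eqref{b3} follows from $U_1^\pm=\teta^\pm/W''(\pm u_*)$.
\end{proof}

\section{Stability estimates}\label{sec:stab}

\subsection{The linearized operator}

Let $h_A=K_\eps*\chi_A+\eps\teta_A$. In case (C), set $\tau_A=0$ and $G=g'(\chi_A)$. In
case (N), set
\[
 \tau_A=1/\de_h\Phi(\chi_A,h_A),\qquad
 G=-\tau_A\,\de_r\Phi(\chi_A,h_A)-\frac{\eps^2}2\de_t\tau_A.
\]
Since $h_A=g(\chi_A)+O(\eps)$, in both cases $G=g'(\chi_A)+O(\eps)$. We define
$\cL r=Gr-K_\eps*r$. We fix $Z$ so large that the support of $K$ lies in
$\{|y|<Z\}$ and that $G-1\ge\kappa$ outside the layer $S=\{|d|<Z\eps\}$.

The vector fields $X_i=\zeta(e_i-\de_id\,\nabla d)$ are tangent to the level sets of
$d$, so $|X_i\cdot\nabla\chi_A|\le C$. Also, integration along the normals gives
\begin{equation}\label{trace}
 \int\omega v^2\le C\|v\|^2+C\int_{|d|<\delta}|v||\de_\nu v|,\qquad
 \int(\omega+\eps\omega^2)(Ea)^2\le C\|a\|_{L^2(\Gamma_t)}^2,
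\end{equation}
where $\de_\nu=\nabla d\cdot\nabla$. In the same way,
$\int\omega|\nabla Ea|^2\le C\|a\|_{H^1(\Gamma_t)}^2$.

\begin{lemm}\label{l:Psi}
There is a function $\Psi>0$ such that $\Psi\ge\kappa$ on $S$ and
\[
 \Psi+\sum_i|X_i\cdot\nabla\Psi|\le C\eps\omega,\qquad |\cL\Psi|\le C\eps^2,\qquad
 \cL\Psi\ge-C_0\eps^2\Psi.
\]
\end{lemm}

\begin{proof}
Differentiating the second equation satisfied by $\chi_A$ and using \eqref{b2}, we obtain
\[
 \cL\nabla\chi_A=-\eps^2\Big(\tau_A\de_t\nabla\chi_A+\frac12\de_t\tau_A\nabla\chi_A\Big)+O(\eps).
\]
Let $\bar\nu=\zeta\nabla d$ and $\Psi_0=\eps\bar\nu\cdot\nabla\chi_A$. Then
\[
 \cL\Psi_0=\eps\bar\nu\cdot\cL\nabla\chi_A
 +\eps\int K_\eps(x-y)\big(\bar\nu(x)-\bar\nu(y)\big)\cdot\nabla\chi_A(y)\,dy.
\]
The last term is $O(\eps^2)$. Indeed, $\nabla\chi_A=\eps^{-1}\de_zU\,\nabla d+O(1)$, and
near $\Gamma$ we have
$(\bar\nu(x)-\bar\nu(y))\cdot\bar\nu(y)=-\frac12|\bar\nu(x)-\bar\nu(y)|^2$. Hence
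\[
 \cL\Psi_0=-\eps(Ef)(d/\eps-E\rho_1)+O(\eps^2),\qquad
 f:=V\Big(\tau_0(q)q''+\frac12(\tau_0(q))'q'\Big),
\]
where $q=q(z,\nu)$. Since $fq'=\frac V2(\tau_0(q)q'^2)'$, Lemma~\ref{l:front}(ii) gives
$v$ with $\ell_\nu v=f$. We set
\[
 \Psi=\Psi_0+\eps(Ev)(d/\eps-E\rho_1)+A\eps^2.
\]
Then $\cL\Psi=A\eps^2(G-1)+O(\eps^2)$, with a remainder independent of $A$. We fix $A$ so
that $\cL\Psi\ge\eps^2$ outside $S$. On $S$ we have $\Psi=q'+O(\eps)\ge\kappa$. At a
nonpositive minimum of $\Psi$, which would lie outside $S$, we would have
$\cL\Psi\le(G-1)\Psi\le0$. Therefore $\Psi>0$. The stated bounds follow.
\end{proof}

By the symmetry of $K$, the form $\cQ(r):=(\cL r,r)+C_0\eps^2\|r\|^2$ satisfies
\begin{equation}\label{gs}
 \cQ(\Psi v)=\int(\cL\Psi+C_0\eps^2\Psi)\Psi v^2
 +\frac12\iint K_\eps(x-y)\Psi(x)\Psi(y)\big(v(x)-v(y)\big)^2.
\end{equation}
Both terms are nonnegative, so $\cQ\ge0$. This suffices in case (N). In case (C) we need
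to know what $\cQ$ controls.

\begin{lemm}\label{l:dec}
Every $r\in L^2(\TT)$ can be written as $r=\eps^{-1}\Psi Ea+r_\perp$ in such a way that
$\cE:=\|a\|_{H^1(\Gamma_t)}^2+\eps^{-1}\|r_\perp\|^2$ satisfies
\begin{equation}\label{coer}
 \|a\|_{L^2(\Gamma_t)}^2\le C\|r\|_{-1}\cE^{1/2}+C\eps\cE,\qquad
 \cE\le C\eps^{-1}(\cL r,r)+C\|r\|_{-1}^2.
\end{equation}
\end{lemm}

\begin{proof}
Let $v=\eps r/\Psi$. We first claim that, for each fixed $A$,
\begin{equation}\label{chain}
 \eps^{-n}\iint_{S\times S,\ |x-y|\le A\eps}\big(v(x)-v(y)\big)^2\le C_A\,\eps^2\cQ(r).
\end{equation}
For small $A=A_0$ this follows from \eqref{gs}, since $K(0)>0$ and $\Psi\ge\kappa$ on $S$.
For general $A$, use normal coordinates to cover $S$, with bounded overlap, by sets of
diameter at most $A_0\eps/2$ and measure at least $\kappa\eps^n$. Two points of $S$ at
distance at most $A\eps$ are joined by a chain of a bounded number of intersecting sets.
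The triangle inequality along the chain, averaged over the intermediate points, gives
\eqref{chain}.

Let $a$ be the restriction of $K_\eps*v$ to $\Gamma_t$. It involves only values of $v$ in
$S$. Recall that $\int K_\eps=1$ and $\int\nabla K_\eps=0$, and that a ball of radius
$C\eps$ meets $\Gamma_t$ in a set of area $O(\eps^{n-1})$. Jensen's inequality and
\eqref{chain} then give
\[
 \|v-Ea\|_{L^2(S)}^2+\eps^3\|\nabla_\Gamma a\|_{L^2(\Gamma_t)}^2\le C\eps^2\cQ(r),\qquad
 \|a\|_{L^2(\Gamma_t)}^2\le C\eps\|r\|^2.
\]
In particular, $r_\perp=\eps^{-1}\Psi(v-Ea)$ satisfies
$\|r_\perp\|_{L^2(S)}^2\le C\cQ(r)$.

By \eqref{gs} and Lemma~\ref{l:Psi},
\[
 \cQ(\eps^{-1}\Psi Ea)\le C\eps\int\omega\big((Ea)^2+|\nabla Ea|^2\big)
 \le C\eps\|a\|_{H^1(\Gamma_t)}^2.
\]
Since $(\cL r_\perp,r_\perp)\ge\int(G-1)r_\perp^2$ and $\cQ\ge0$, we infer
\[
 \kappa\|r_\perp\|^2\le\cQ(r_\perp)+C\|r_\perp\|_{L^2(S)}^2
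 \le C\cQ(r)+C\eps\|a\|_{H^1(\Gamma_t)}^2.
\]
Collecting these bounds and using \eqref{trace}, we arrive at
\[
 \cE\le C\eps^{-1}(\cL r,r)+C\eps\|r\|^2
 \le C\eps^{-1}(\cL r,r)+C\|a\|_{L^2(\Gamma_t)}^2+C\eps^2\cE.
\]
Finally,
$\kappa\|a\|_{L^2(\Gamma_t)}^2\le\eps^{-1}\int\Psi(Ea)^2=(r,Ea)-(r_\perp,Ea)$. This gives
the first inequality in \eqref{coer}, and the second one follows by absorption.
\end{proof}

The mobility $m_A=m(\chi_A)$ varies by order one across the layer, so its time derivative
has size $\omega$. The next lemma controls the resulting term.

\begin{lemm}\label{l:tr}
Let $r\in H^1(\TT)$ have mean zero, and let $-\dive(m_A\nabla\varphi)=r$. Then
\[
 \int\omega|\nabla\varphi|^2\le C\|\nabla\varphi\|^2+C\|\nabla\varphi\|\cE^{1/2}+C\eps\cE.
\]
\end{lemm}

\begin{proof}
Put $\varphi_i=X_i\cdot\nabla\varphi$. We test the equation by $\dive(X_i\varphi_i)$ and
integrate by parts. Since $\dive(m_AX_i)$ is bounded,
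\[
 \int m_A|\nabla\varphi_i|^2\le C\|\nabla\varphi\|\|\varphi_i\|_{H^1}
 +\big|(r,\dive(X_i\varphi_i))\big|.
\]
By Lemmas~\ref{l:Psi} and~\ref{l:dec} and by \eqref{trace}, the last term is at most
\[
 C\|r_\perp\|\|\varphi_i\|_{H^1}+C\int\omega\big(|Ea|+|\nabla Ea|\big)|\varphi_i|
 \le C\cE^{1/2}\|\varphi_i\|_{H^1}.
\]
Hence $\|\varphi_i\|_{H^1}\le C(\|\nabla\varphi\|+\cE^{1/2})$.

Now let $j=m_A\bar\nu\cdot\nabla\varphi$. For $|d|<\delta$ we have
$m_A\nabla\varphi=j\nabla d+\sum_im_A\varphi_iX_i$. Taking the divergence, we get
\[
 |\de_\nu j|\le C\Big(\omega|Ea|+|r_\perp|+|\nabla\varphi|+\sum_i|\nabla\varphi_i|\Big).
\]
We apply \eqref{trace} to $j$ and to each $\varphi_i$, and obtain
\[
 \int\omega|\nabla\varphi|^2\le C\|\nabla\varphi\|\big(\|\nabla\varphi\|+\cE^{1/2}\big)
 +C\|a\|_{L^2(\Gamma_t)}\Big(\int\omega|\nabla\varphi|^2\Big)^{1/2}.
\]
We conclude by \eqref{coer}, since $\|r\|_{-1}\le C\|\nabla\varphi\|$.
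\end{proof}

\subsection{Nonlinear stability under rough perturbations}

Let $p_*=2+4/n\in(2,4]$ and $Q_t=\TT\times(0,t)$. We shall use the parabolic embedding
\begin{equation}\label{emb}
 \|v\|_{L^{p_*}(Q_t)}\le C\Big(\sup_{[0,t]}\|v\|+\|\nabla v\|_{L^2(Q_t)}\Big).
\end{equation}

\begin{prop}\label{p:C}
In case {\rm(C)}, let $\chi\in C([0,T];L^2)\cap L^2(0,T;H^1)$ satisfy $|\chi|\le2$ and
$\chi_t=\cN(\chi)+F$. If
$\|\chi(0)-\chi_0^\eps\|+\|F\|_{L^2(0,T;H^{-1})}\le3\eps^k$, then
$\sup_{[0,T]}\|\chi-\chi_A\|\le C\eps^{k-5}$.
\end{prop}

\begin{proof}
{\bf Linear estimate.} The linearization of \eqref{GL} at $\chi_A$, with a source $F_1$,
can be written in the two forms
\begin{align}\label{lc1}
 r_t&=\dive\big(\eps^{-1}m_A\nabla\cL r+br\big)+F_1\\
 \label{lc2}
 &=\eps^{-1}\dive\big(\nabla r-m_A\nabla K_\eps*r+2\beta\chi_Ar\,\nabla K_\eps*\chi_A\big)+F_1.
\end{align}
Here $b=\eps^{-1}m'(\chi_A)\nabla(g(\chi_A)-K_\eps*\chi_A)$ is bounded, by \eqref{b2}.

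Assume first that $r$ has mean zero at all times. Let $\varphi$ be the function of
Lemma~\ref{l:tr}, with mean zero. Testing \eqref{lc1} by $\varphi$, we get
\[
 \frac12\frac{d}{dt}\int m_A|\nabla\varphi|^2+\eps^{-1}(\cL r,r)
 =-\int r\,b\cdot\nabla\varphi-\frac12\int\de_tm_A|\nabla\varphi|^2+\langle F_1,\varphi\rangle.
\]
We have $|\de_tm_A|\le C\omega$ and $|r|\le C\omega|Ea|+|r_\perp|$. So the right hand side is
at most
\[
 C\Big(\|a\|_{L^2(\Gamma_t)}^2+\int\omega|\nabla\varphi|^2+\|r_\perp\|^2+\|F_1\|_{-1}^2\Big).
\]
By Lemmas~\ref{l:dec} and~\ref{l:tr} and Young's inequality, this is at most
$\eps^{-1}(\cL r,r)+C\|\nabla\varphi\|^2+C\|F_1\|_{-1}^2$. Gronwall's lemma therefore
applies, with a constant independent of $\eps$.

In general the mean $\bar r$ of $r$ satisfies $\bar r'=\langle F_1,1\rangle$. Then $r-\bar r$
solves \eqref{lc1} with a source whose $H^{-1}$ norm is at most
$C\|F_1\|_{-1}+C\eps^{-2}|\bar r|$. Hence
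\[
 \sup_{[0,t]}\|r\|_{-1}\le C\eps^{-2}\Lambda(t),\qquad
 \Lambda(t):=\|r(0)\|+\|F_1\|_{L^2(0,t;H^{-1})}.
\]
Next we test \eqref{lc2} by $r$ and use $\|r\|^2\le\|r\|_{-1}\|r\|_{H^1}$. This gives
\[
 \frac d{dt}\|r\|^2+\frac1{2\eps}\|\nabla r\|^2\le C\eps^{-5}\|r\|_{-1}^2+C\|F_1\|_{-1}^2.
\]
Thus $y(t):=\sup_{[0,t]}\|r\|+\|\nabla r\|_{L^2(Q_t)}$ satisfies
$y(t)\le C\eps^{-5}\Lambda(t)$.

\smallskip\noindent{\bf Nonlinear terms.} The difference $r=\chi-\chi_A$ solves \eqref{lc2} with
\[
 F_1=F+O(\eps^k)+\beta\eps^{-1}\dive\big(r^2\nabla K_\eps*\chi_A+(2\chi_Ar+r^2)\nabla K_\eps*r\big).
\]
Since $|r|\le3$, the norm of the last term in $L^2(0,t;H^{-1})$ is at most
$C\eps^{-2}\|r\|_{L^4(Q_t)}^2\le C\eps^{-2}\|r\|_{L^{p_*}(Q_t)}^{p_*/2}$. By \eqref{emb},
\[
 y(t)\le C\eps^{k-5}+C\eps^{-7}y(t)^{1+2/n}.
\]
The function $y$ is continuous, $y(0)\le3\eps^k$, and $2(k-5)/n>7$. A continuity argument
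yields $y(T)\le C\eps^{k-5}$.
\end{proof}

\begin{prop}\label{p:N}
In case {\rm(N)}, let $\chi\in H^1(0,T;L^2)$ and
$\tilde\teta\in C([0,T];L^2)\cap L^2(0,T;H^1)$ solve
\[
 \tilde\teta_t+\chi_t=\Delta\tilde\teta,\qquad
 \eps^2\chi_t=\Phi(\chi,K_\eps*\chi+\eps\tilde\teta)+F.
\]
If $\|\chi(0)-\chi_0^\eps\|_{L^{p_*}}+\|\tilde\teta(0)-\teta_0^\eps\|+\|F\|_{L^{p_*}(Q)}\le3\eps^k$,
then
\[
 \sup_{[0,T]}\big(\|\chi-\chi_A\|+\|\tilde\teta-\teta_A\|\big)\le C\eps^{k-4}.
\]
\end{prop}

\begin{proof}
Let $r=\chi-\chi_A$, $w=\tilde\teta-\teta_A$ and $v=K_\eps*r+\eps w$. Then
\[
 w_t+r_t=\Delta w+F_1,\qquad
 \eps^2\Big(\tau_Ar_t+\frac12\de_t\tau_A\,r\Big)+\cL r=\eps w+\tau_AF_2.
\]
Here $F_1=O(\eps^k)$, and $F_2$ is the sum of $F$, of a term $O(\eps^k)$, and of the Taylor
remainder of $\Phi$.

We test the first equation by $\varphi=(1-\Delta)^{-1}(w+r)$ and the second by $r/\eps$.
Adding, we find
\begin{multline*}
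 \frac12\frac d{dt}\Big(\|w+r\|_{-1}^2+\eps\int\tau_Ar^2\Big)+\|w\|^2+\eps^{-1}(\cL r,r)\\
 =(w+F_1,\varphi)+\eps^{-1}(\tau_AF_2,r).
\end{multline*}
Since $\cQ\ge0$ and $\kappa\le\tau_A\le C$, Gronwall's lemma gives
\[
 \sup_{[0,t]}\|r\|+\|w\|_{L^2(Q_t)}\le C\eps^{-2}\Lambda(t),\qquad
 \Lambda(t):=\eps^k+\|F_2\|_{L^2(Q_t)}.
\]
By the second equation, $\|r_t\|_{L^2(Q_t)}\le C\eps^{-4}\Lambda(t)$. The energy estimate for
the heat equation then yields
\[
 y(t):=\sup_{[0,t]}(\|r\|+\|w\|)+\|\nabla w\|_{L^2(Q_t)}\le C\eps^{-4}\Lambda(t).
\]

By \eqref{emb}, $\|v\|_{L^{p_*}(Q_t)}\le C\eps^{-1}y(t)$. As $\de_r\Phi\le-\kappa$, we also have
the pointwise inequality
\begin{equation}\label{damp}
 \eps^2\de_t|r|+\kappa|r|\le C|v|+|F|+C\eps^k,
\end{equation}
whence $\|r\|_{L^{p_*}(Q_t)}\le C\eps^k+C\eps^{-1}y(t)$. The Taylor remainder is bounded both
by $C(|r|+|v|)$ and by $C(|r|+|v|)^2$, hence by $C(|r|+|v|)^{p_*/2}$. Therefore
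$y(t)\le C\eps^{k-4}+C\eps^{-6}y(t)^{1+2/n}$, and we conclude as before.
\end{proof}

\section{Proof of Theorem~\ref{t:K}}\label{sec:K}

Let $\lambda=L^{-1/(n+4)}$. By \eqref{scale}, $\lambda\le\eps^{2k+7}$. Let $\phi_\lambda$ be a
standard mollifier of radius $\lambda$, and set
\[
 u=\phi_\lambda*s,\qquad v_i=\phi_\lambda*(s\,s^{(i)}),\qquad s^{(i)}=s(\cdot+e_i/L).
\]
We shall show that $u$, after removing a small martingale, satisfies the hypotheses of
Proposition~\ref{p:C}.

\smallskip\noindent{\bf Equation for the averaged spin.} The field $h=K_\eps*s$ satisfies
$|\nabla^jh|\le C_j\eps^{-j}$ for every configuration. Consider the bond $b$ joining the
cells $x$ and $x'=x+e_i/L$. The exchange across $b$ changes $\mathcal H$ by
\[
 (s_x-s_{x'})\big((Ph)_x-(Ph)_{x'}\big)+O\big((\eps L)^{-n-2}\big).
\]
Its rate is therefore $\eps^{-1}L^2(1+a_b)$, where
\begin{equation}\label{rate}
 a_b=\frac\beta{2L}(s_x-s_{x'})\,\de_ih(x)+O\big((\eps L)^{-2}\big)=O\big((\eps L)^{-1}\big).
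\end{equation}
Let $\cG$ be the generator. For smooth $f$, a summation by parts gives
\[
 \cG\int sf=\eps^{-1}\int\Big(s\Delta f+\beta\sum_i(1-s\,s^{(i)})\de_ih\,\de_if\Big)
 +O\big(\eps^{-3}L^{-1}\|f\|_{C^3}\big).
\]
We take $f=\phi_\lambda(y-\cdot)$, for which $L^{-1}\|f\|_{C^3}\le C\lambda$. Since
\[
 \phi_\lambda*\big((1-s\,s^{(i)})\de_ih\big)=(1-v_i)\,\de_iK_\eps*u+O(\lambda\eps^{-2}),
\]
we obtain
\begin{equation}\label{drift}
 \|\cG u-\cN(u)\|_{-1}\le C\eps^{-2}\sum_i\|v_i-u^2\|+C\eps^{-3}\lambda.
\end{equation}

The process $M(t)=u(t)-u(0)-\int_0^t\cG u$ is a martingale. Its jumps have size at most
$CL^{-n-1}\lambda^{-2n-1}$ in $H^n(\TT)$, and the total jump rate is at most
$C\eps^{-1}L^{n+2}$. By Doob's inequality,
\begin{equation}\label{mart}
 \EE\sup_{[0,T]}\|M\|_{H^n}^2\le C\eps^{-1}L^{-n}\lambda^{-4n-2}
 =C\eps^{-1}\lambda^{n^2-2}\le C\eps^{-1}\lambda^2.
\end{equation}

\smallskip\noindent{\bf Replacement estimate.} It remains to control the first term on the
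right of \eqref{drift}.

\begin{lemm}\label{l:repl}
We have $\EE\int_0^T\|v_i-u^2\|^2dt\le C\lambda/\eps$.
\end{lemm}

\begin{proof}
Let $\langle\cdot\rangle$ be the uniform average over configurations, and let $f_t$ be the
density of the law of $s(t)$ with respect to it. Write $\nabla_b$ for the increment under the
exchange across $b$, and $D_b=\langle(\nabla_b\sqrt{f_t})^2\rangle$. Using
$\langle\sqrt{f_t}\,\nabla_b\sqrt{f_t}\rangle=-D_b/2$ and \eqref{rate}, we get
\[
 \frac d{dt}\langle f_t\log f_t\rangle\le2\big\langle\sqrt{f_t}\,\cG\sqrt{f_t}\big\rangle
 \le-\frac{L^2}{2\eps}\sum_bD_b+C\eps^{-3}L^n.
\]
The entropy lies between $0$ and $L^n\log2$. Moreover,
$\langle|\nabla_bf_t|\rangle\le2D_b^{1/2}$. Hence
\begin{equation}\label{tv}
 \int_0^TL^{-n}\sum_b\langle|\nabla_bf_t|\rangle\,dt\le\frac C{\eps L}.
\end{equation}

Fix a point $y$, in the cell $x$. Each of $v_i^2$, $v_iu^2$ and $u^4$, evaluated at $y$, is a
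convex combination of products of four spins located within distance $C\lambda$ of $x$. The
products in which a cell is repeated have total weight at most $C(\lambda L)^{-n}\le C\lambda$.

Any four distinct cells of this kind can be moved to the reference cells $x+je_1/L$,
$0\le j\le3$, by four transpositions. This takes at most $C\lambda L$ nearest neighbour
exchanges. Permutations preserve the uniform measure. So the expectations of the given product
and of the reference product differ by at most the sum of $\langle|\nabla_bf_t|\rangle$ over
the bonds used. The reference expectation cancels in $v_i^2-2v_iu^2+u^4$.

We choose the bonds covariantly under lattice translations. Integration in $y$ then replaces
each $\langle|\nabla_bf_t|\rangle$ by its average over the translates of $b$. By \eqref{tv},
the total is at most $C\lambda L/(\eps L)+C\lambda$.
\end{proof}

\noindent{\bf Conclusion.} By the independence of the initial spins,
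\[
 \EE\|u(0)-\chi_0^\eps\|^2\le C(\lambda L)^{-n}+C\lambda^2\eps^{-2}.
\]
We combine this with \eqref{drift}, \eqref{mart}, Lemma~\ref{l:repl} and
$\lambda\le\eps^{2k+7}$. Chebyshev's inequality shows that, with probability at least $1-C\eps$,
\[
 \|u(0)-\chi_0^\eps\|\le\eps^k,\quad \|\cG u-\cN(u)\|_{L^2(0,T;H^{-1})}\le\eps^k,\quad
 \sup_{[0,T]}\|M\|_{H^n}\le\eps^{k+3}.
\]
On this event, $\chi=u-M$ satisfies $|\chi|\le2$ and $\chi_t=\cG u$. Moreover,
$\|\cN(u)-\cN(\chi)\|_{-1}\le C\eps^{-2}\|M\|_{H^1}$. Thus Proposition~\ref{p:C} applies to
$\chi$. Since $\|s-u\|_{-1}\le C\lambda$, we obtain
\begin{equation}\label{close}
 \sup_{[0,T]}\|s-\chi_A\|_{-1}\le C\eps^{k-5}.
\end{equation}
Now \eqref{r1} follows from \eqref{b1} and \eqref{trace}. As
$\|K_\eps\|_{H^1}\le C\eps^{-n/2-1}$, \eqref{close} also gives
$|K_\eps*(s-\chi_A)|\le C\eps^2$ on $\overline Q$. Hence \eqref{r2} and \eqref{r3} follow from
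\eqref{b1} and \eqref{b3}. Theorem~\ref{t:K} is proved.

\section{Proof of Theorem~\ref{t:G}}\label{sec:G}

We are in case (N), with $\Phi(r,h)=\tanh(\beta h)-r$. The spins satisfy
\[
 ds=\eps^{-2}\big(\tanh(\beta Ph)-s\big)dt+dM,\qquad
 d(\teta^\eps+s)=\Delta\teta^\eps\,dt.
\]
The values of $M$ in the different cells are orthogonal martingales, each with quadratic
variation growing at a rate at most $4\eps^{-2}$.

\smallskip\noindent{\bf Separation of the noise.} Define $\chi$ and $\xi$ by
\[
 \eps^2\chi_t=\tanh(\beta Ph)-\chi,\qquad \chi(0)=P\chi_0^\eps,\qquad \xi=s-\chi.
\]
Then $|\chi|\le1$ and $d\xi=-\eps^{-2}\xi\,dt+dM$. Let
\[
 \teta^\xi(t)=\eps^{-2}\int_0^te^{(t-t')\Delta}\xi(t')\,dt'-\int_0^te^{(t-t')\Delta}\,dM(t'),
 \qquad \tilde\teta=\teta^\eps-\teta^\xi.
\]
Then $\tilde\teta_t+\chi_t=\Delta\tilde\teta$ and $\tilde\teta(0)=\teta_0^\eps$. Since
$|\chi_t|\le2\eps^{-2}$, we have $\|\nabla\tilde\teta\|_{L^2(Q)}\le C\eps^{-2}$. With
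$\tilde h=K_\eps*\chi+\eps\tilde\teta$, the pair $(\chi,\tilde\teta)$ solves the system of
Proposition~\ref{p:N}, where
\[
 F=\tanh(\beta Ph)-\tanh(\beta\tilde h).
\]

\smallskip\noindent{\bf Size of the noise.} For $j\in\mathbb Z^n$, let $a_j$ be the sum over
all cells of the squared modulus of the $j$-th Fourier coefficient of the indicator function
of the cell. Then $a_j\le L^{-n}$ and $\sum a_j=1$. Splitting the sum at $|j|=L^{1/2}$, we get
\[
 \sum_j\frac{a_j}{1+|j|^2}\le\frac CL.
\]
Hence $\EE\|\xi(0)\|_{-1}^2\le C/L$ and, by Doob's inequality,
$\EE\sup\|M\|_{-1}^2\le C\eps^{-2}/L$. The equation for $\xi$ gives
$\sup\|\xi\|_{-1}\le\|\xi(0)\|_{-1}+2\sup\|M\|_{-1}$. Applying It\^o's isometry to each Fourier
mode of the stochastic integral in $\teta^\xi$, we conclude that
\[
 \EE\sup_{[0,T]}\|\xi\|_{-1}^2\le C\eps^{-2}L^{-1},\qquad
 \sup_{[0,T]}\EE\|\teta^\xi\|^2\le C\eps^{-6}L^{-1}.
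\]
Moreover, $|F|\le2$ and
\[
 \|F\|\le\beta\|h-\tilde h\|+\beta\|P\tilde h-\tilde h\|
 \le C\big(\eps^{-1}\|\xi\|_{-1}+\|\teta^\xi\|+L^{-1}\|\nabla\tilde h\|\big).
\]
Therefore $\EE\|F\|_{L^{p_*}(Q)}^{p_*}\le C\eps^{-6}L^{-1}$.

\smallskip\noindent{\bf Conclusion.} By \eqref{scale}, $L\ge\eps^{-4k-7}$. Thus, with
probability at least $1-C\eps$, each of $\|F\|_{L^{p_*}(Q)}$, $\sup\|\xi\|_{-1}$ and
$\|\teta^\xi\|_{L^2(Q)}$ is at most $\eps^k$. Also,
$|\chi(0)-\chi_0^\eps|\le C/(\eps L)\le\eps^k$. On this event, Proposition~\ref{p:N} gives
\eqref{close} and $\|\teta^\eps-\teta_A\|_{L^2(Q)}\le C\eps^{k-4}$. We obtain
\eqref{r1}--\eqref{r3} as in Section~\ref{sec:K}, and the bound on $\teta^\eps-\teta$ from
\eqref{b1}. Theorem~\ref{t:G} is proved.

\section{The nonlocal phase-field system}\label{sec:pf}

We finally return to \eqref{pf1}--\eqref{pf2}, for which the interface conditions in
\eqref{limit} were obtained formally in \cite{CCE}. The potential may be smooth or singular at
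the ends of $I$. The condition $g'>0$ in Assumption~\ref{a:W} corresponds to the monotonicity
assumption under which the attractor is constructed in \cite{GS}.

\begin{teor}\label{t:pf}
Let Assumptions~\ref{a:K} and~\ref{a:W} hold. Let $(\Gamma,\teta)$ be a smooth solution on
$[0,T]$ of \eqref{limit} with $c=m_*=\tau_0=1$. Let $\eps$ be small, and take initial data within
distance $\eps^{4n+6}$ of $(\chi_0^\eps,\teta_0^\eps)$ in $L^\infty(\TT)$. Then
\eqref{pf1}--\eqref{pf2} has a unique bounded solution $(\chi^\eps,\teta^\eps)$ on $[0,T]$ such
that $\chi^\eps$ takes values in a compact subset of $I$. Almost everywhere in $Q$,
\[
 |\teta^\eps-\teta|\le C\eps,\qquad
 |\chi^\eps-u_*\sign d|\le C\eps+C(1+|d|/\eps)^{-2}.
\]
\end{teor}

\begin{proof}
With $g$ modified as in Section~\ref{sec:approx}, the system is semilinear and globally
Lipschitz in $L^\infty(\TT)^2$. So it has a unique bounded solution. Let $r=\chi^\eps-\chi_A$ and
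$w=\teta^\eps-\teta_A$, and set
\[
 X=\|r\|_{L^\infty(Q)}+\|w\|_{L^\infty(Q)},\qquad y=\sup_{[0,T]}(\|r\|+\|w\|).
\]
Proposition~\ref{p:N} gives $y\le C\eps^{k-4}$. By \eqref{damp},
\[
 \|r\|_{L^\infty(Q)}\le C\big(\eps^k+\eps^{-n/2}y+\|w\|_{L^\infty(Q)}\big).
\]
The heat semigroup maps $L^n$ to $L^\infty$ with norm at most $Ct^{-1/2}$ for $t\le T$. Hence
\[
 \|w\|_{L^\infty(Q)}\le C\eps^k+C\sup_{[0,T]}\|r_t\|_{L^n}
 \le C\eps^{k-2}+C\eps^{-2}y^{2/n}X^{1-2/n}.
\]
By Young's inequality, $X\le C\eps^{k-2}+C\eps^{-n}y\le C\eps^2$. The stated bounds now follow
from \eqref{b1}, which also shows that $\chi^\eps$ stays in the region where $g$ was not
modified. Uniqueness holds because $g$ is Lipschitz on compact subsets of $I$.
\end{proof}

\end{document}
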